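\documentclass[12pt]{article}

\usepackage{amssymb, amsmath, amsthm, url}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cost}{cost}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}

\begin{document}
\title{Improved bi-criteria and true approximation algorithms for $k$-means}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Euclidean $k$-means in arbitrary dimension, when an algorithm may open $\beta k$ centers and is compared with the best solution that has $k$ centers. For every fixed $\beta\ge1$ and $\eps>0$, we give a polynomial-time algorithm with approximation factor $\alpha(\beta)+\eps$, where $\alpha(\beta)=1+1.7\,e^{1-\beta}$. For example, $\alpha(2)<1.63$ and $\alpha(3)<1.24$. This improves the known trade-off for every $\beta$. At $\beta=1$ we obtain a $(2.7+\eps)$-approximation with no extra centers, where the best previous factor was $11/3+\eps$. The analysis rests on a new rule for closing fractional centers, which depends on the points that the centers share rather than on the distances between them.
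\end{abstract}

\section{Introduction}

This paper concerns the following standard formulation of geometric clustering.

\begin{definition}
An instance of \emph{$k$-means} consists of a set $X$ of $n$ points in $\bbR^d$ and an integer $k\ge1$. We seek a set $S\subset\bbR^d$ of at most $k$ centers that minimizes $\cost(S)=\sum_{x\in X}\min_{c\in S}\|x-c\|^2$. The minimum is denoted by $\OPT_k$.
\end{definition}

Both $k$ and $d$ are part of the input. The problem is APX-hard \cite{ACKS}, and the methods most used in practice, Lloyd's algorithm \cite{Lloyd} and $k$-means{\sc++} \cite{AV}, do not have a constant approximation factor. Local search gives the factor $9+\eps$ \cite{Kanungo}. Primal--dual algorithms lowered this to $6.357$ \cite{ANSW} and $5.912$ \cite{CEMN}, and dual fitting lowered it to $4+\eps$ \cite{CCGGLW} and $3+\ln2+\eps$ \cite{Spectral}. The best factor that we know of is $11/3+\eps$. It was obtained in October 2026 by Byrka et al.\ \cite{Byrka2}, who refined the iterative rounding method of \cite{Byrka1}.

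A \emph{$(\beta,\alpha)$ bi-criteria approximation} may open $\beta k$ centers and must have cost at most $\alpha\cdot\OPT_k$. Running $k$-means{\sc++} for extra steps gives constant $\alpha$ and $\beta$ \cite{ADK,Wei}. Makarychev, Makarychev, Sviridenko, and Ward \cite{MMSW} gave a guarantee for every $\beta>1$, which starts at $9+\eps$ and tends to $1$ exponentially fast. Hsu and Telgarsky \cite{HT} analyzed the greedy addition of centers, which turns an $\alpha$-approximation into a $(\beta,1+(\alpha-1)e^{1-\beta}+\eps)$-approximation. Applied to \cite{Byrka2}, this yields $1+\frac83e^{1-\beta}+\eps$, the best trade-off that we can derive from earlier work. We replace $\frac83$ by $1.7$; see Table~\ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{l|ccccc}
$\beta$ & $1$ & $1.3$ & $1.5$ & $2$ & $3$\\ \hline
\cite{Kanungo,MMSW} & $9+\eps$ & $6.45$ & $4.8$ & $2.59$ & $1.4$\\
\cite{Byrka2} with greedy additions & $3.67$ & $2.98$ & $2.62$ & $1.99$ & $1.37$\\
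This paper & $2.7+\eps$ & $2.26$ & $2.04$ & $1.63$ & $1.24$
\end{tabular}
\caption{Approximation factors with $\beta k$ centers, rounded up.}\label{tab}
\end{table}

As in \cite{MMSW}, we first pass to a problem with finitely many possible centers.

\begin{definition}
An instance of \emph{$k$-median with squared Euclidean distances} consists of finite sets $X,\calC\subset\bbR^d$ and an integer $k\ge 1$. We seek a set $S\subseteq\calC$ of at most $k$ centers that minimizes $\cost(S)$.
\end{definition}

When a fractional solution to this problem is rounded, a point $x$ may lose its center $i$. It can then be sent to a center $j$ of another point $x'$ served by $i$. The relaxed triangle inequality used in \cite{MMSW} charges the route $x\to i\to x'\to j$ nine times the average cost of its three hops. But if the route is a trajectory of a stationary reversible Markov chain in Euclidean space, its expected cost is at most \emph{three} times that of one hop. This is the Markov type~2 property of Hilbert space \cite{Ball}. We do not use that property directly, but it motivates our main construction: we reroute points according to a flow that is balanced at every point, and we bound the cost for a whole cluster at once.

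\subsection{Our Results}

\begin{theorem}\label{thm:main}
For every fixed $\beta\ge1$ and $\eps>0$, there is a polynomial-time algorithm for $k$-means that opens at most $\beta k$ centers and has cost at most $(\alpha(\beta)+\eps)\OPT_k$, where
$$\alpha(\beta)=1+1.7\,e^{1-\beta}.$$
The algorithm is deterministic for $\beta>1$. For $\beta=1$, it is randomized and succeeds with high probability.
\end{theorem}

The main step is Theorem~\ref{thm:additive}, which gives a solution with $k+O_\eps(1)$ centers whose cost is within a factor $2.7+O(\eps)$ of the standard linear program. We do not claim that $2.7$ is optimal. Some use of Euclidean geometry is unavoidable, since for squared distances in general metrics the problem is hard to approximate within any factor below $1+8/e$ \cite{JMS}.

Several ingredients come from earlier work. The form of our potential function, and the principle of closing every fractional center at total rate one, are due to Byrka et al.\ \cite{Byrka1}. The idea that a point should keep part of its old assignment when one of its own centers opens appears in \cite{OAI,Byrka2}. Deterministic proportional updates of the openings are used in \cite{HMM}. To control the number of centers, we follow \cite{Byrka2} in splitting large updates and tracking an exponential function of the total opening. Our final rounding step adapts the method of Krishnaswamy, Li, and Sandeep \cite{KLS}. The main new ingredients are the closing rule (Lemma~\ref{lem:rates}) and its geometric analysis (Lemmas~\ref{lem:cluster} and~\ref{lem:pair}). In \cite{Byrka1,Byrka2,OAI,HMM}, by contrast, a center is closed by the centers nearest to it, and the rerouting cost is bounded one point at a time.

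Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:reduction} recalls the reduction to a finite set of centers. Section~\ref{sec:alg} presents the main algorithm; two of its lemmas are proved in Appendix~\ref{app:alg}. We derive Theorem~\ref{thm:main} for $\beta>1$ in Section~\ref{sec:greedy}, and for $\beta=1$ in Appendix~\ref{app:exact}.

\section{Preliminaries}\label{sec:prelim}

\subsection{$k$-means}

All input coordinates are rational. We write $a^+=\max(a,0)$ and $a^-=\max(-a,0)$. For vectors $u_i$ with weights $w_i\ge0$, expanding the squares gives
\begin{equation}\label{eq:variance}
\frac12\sum_{i,j}w_iw_j\|u_i-u_j\|^2=\Big(\sum_iw_i\Big)\Big(\sum_iw_i\|u_i\|^2\Big)-\Big\|\sum_iw_iu_i\Big\|^2 .
\end{equation}
We also use repeatedly that $2\ip{u}{v}\le a\|u\|^2+\|v\|^2/a$ for $a>0$. For a vector $w$ and a set $A$ of indices, $w(A)$ stands for $\sum_{a\in A}w_a$.

\subsection{$k$-median}

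A \emph{partial solution} $(y,z)$ consists of openings $y_c$ and assignments $z_{xc}$, for $c\in\calC$ and $x\in X$, such that
$$0\le z_{xc}\le y_c\qquad\text{and}\qquad z_x:=\sum_{c}z_{xc}\le1 .$$
We let
$$|y|=\sum_cy_c,\qquad \eta_x=1-z_x,\qquad R_x=\sum_cz_{xc}\|x-c\|^2,\qquad R=\sum_xR_x .$$
The standard linear program minimizes $R$ over partial solutions with $|y|\le k$ and $\eta_x=0$ for all $x$. We denote its value by $\LP$.

In the analysis we split centers into co-located copies, as is customary. Suppose that $y_c=\max_xz_{xc}$ for every $c$. Let $t_1<t_2<\cdots$ be the distinct positive values of $z_{xc}$ for a given $c$, and let $t_0=0$. The $s$-th copy of $c$ has weight $t_s-t_{s-1}$ and serves the points $x$ with $z_{xc}\ge t_s$. Let $\calK$ be the set of all copies. Each $i\in\calK$ has a location $c_i$, a weight $y_i>0$, and a nonempty \emph{cluster} $X_i$ of points that it serves. With $C_x=\{i\in\calK:x\in X_i\}$ and $d_{xi}=\|x-c_i\|^2$, we have
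$$z_x=\sum_{i\in C_x}y_i,\qquad R_x=\sum_{i\in C_x}y_id_{xi}.$$
A partial solution defined on copies gives one on $\calC$ by adding up the copies of each center.

\section{Reduction from $k$-means to $k$-median}\label{sec:reduction}

From now on, $\eps\le1/10$ and $1/\eps$ is an integer. We use the following observation of Inaba, Katoh, and Imai.

\begin{theorem}[\cite{Inaba}]\label{thm:reduction}
Let $\calC$ be the set of averages of all sequences of $1/\eps$ points of $X$, with repetitions allowed. Then $|\calC|\le n^{1/\eps}$, and for every $k$ there is a set $S^*\subseteq\calC$ with $|S^*|\le k$ and $\cost(S^*)\le(1+\eps)\OPT_k$.
\end{theorem}

\begin{proof}
Let $Y$ be a cluster of an optimal solution, and let $g$ be its centroid. Moving the center from $g$ to $c$ adds $|Y|\,\|c-g\|^2$ to the cost. If $c$ is the average of $1/\eps$ independent uniform samples from $Y$, the expectation of this quantity is $\eps\sum_{x\in Y}\|x-g\|^2$.
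\end{proof}

For this set of candidates, therefore, $\LP\le(1+\eps)\OPT_k$.

\section{Algorithm for $k$-Median with Squared Euclidean Distances}\label{sec:alg}

\begin{theorem}\label{thm:additive}
There is a deterministic polynomial-time algorithm that, given finite sets $X,\calC\subset\bbR^d$ and an integer $k\ge1$, selects $k+O(\eps^{-4}\log(1/\eps))$ or fewer centers from $\calC$ with cost at most $(2.7+5\eps)\LP$.
\end{theorem}

If $\LP=0$, then $X$ occupies at most $k$ locations, all in $\calC$, and we open them. So assume that $\LP>0$. We use the parameters
$$\kappa=\frac{17}{10},\qquad \alpha=1+\kappa+\eps,\qquad L=\frac{1600}{\eps^2},\qquad\lambda=\frac1{4L^2}.$$
For a nonempty set $S\subseteq\calC$ of open centers, let $b_x=\min_{c\in S}\|x-c\|^2$. The \emph{potential} of a partial solution is
$$\Phi_S(z)=\alpha R+\sum_x\eta_xb_x .$$
Thus the unassigned part of each point is served by $S$, and the fractionally assigned part is charged $\alpha$ times its cost. Let $\varphi:\bbR\to\bbR$ equal $\eps\,\LP\cdot(1+\lambda)^{t-k-1}$ at every integer $t$ and be linear between consecutive integers. Define
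\begin{equation}\label{eq:V}
V(S)=\min_{(y,z)}\ \Phi_S(z)+\varphi\big(|S|+|y|\big),
\end{equation}
where the minimum is over all partial solutions. Since $\varphi$ is strictly increasing, every minimizer has $y_c=\max_xz_{xc}\le1$. Hence only the pieces of $\varphi$ on $[0,2|\calC|]$ matter. Since $\varphi$ is convex, \eqref{eq:V} is a linear program of polynomial size.

\medskip
\textbf{Algorithm.} Let $S$ consist of one arbitrary center. While some $c\in\calC$ satisfies $V(S\cup\{c\})<V(S)$, add it to $S$. Then take a minimizer $(y,z)$ of \eqref{eq:V}, round it to a set $T$ by Lemma~\ref{lem:round}, and output $S\cup T$.

\medskip
\textbf{Analysis.} There are at most $|\calC|$ iterations, so the running time is polynomial. We first derive the theorem from the lemmas, and prove the lemmas afterwards. In what follows, $S$ and $(y,z)$ are those at the end of the loop, $\Phi=\Phi_S(z)$, and $N=|S|+|y|$.

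At the start, an optimal solution of the standard linear program shows that $V\le(\alpha+\eps)\LP$. The value of $V$ only decreases, so
\begin{equation}\label{eq:start}
\Phi+\varphi(N)\le(2.7+2\eps)\LP .
\end{equation}
As $\varphi(N)\ge\eps\,\LP\cdot(1+\lambda)^{N-k-1}$, it follows that $N\le k+O(\eps^{-4}\log(1/\eps))$.

The heart of the proof is that the loop cannot stop while $R$ is a noticeable part of $\Phi$. For every copy $j\in\calK$ we construct a \emph{move}. This is a partial solution whose total opening is $|y|-K_j$, where $K_j\ge0$, and whose potential with respect to $S\cup\{c_j\}$ is at most $\Phi+\Delta_j$. One further move, with parameters $K_0\ge0$ and $\Delta_0$, leaves $S$ unchanged. In Lemma~\ref{lem:moves} we show that
\begin{equation}\label{eq:balance}
K_0+\sum_{j\in\calK}y_jK_j=|y|,\qquad\qquad \Delta_0^-+\sum_{j\in\calK}y_j\Delta_j^-\le2\Phi,
\end{equation}
and that
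\begin{equation}\label{eq:drift}
\Delta_0+\sum_{j\in\calK}y_j\Delta_j\le-(\kappa+\eps)R+\sum_{i\in\calK}y_iE_i,
\end{equation}
where $E_i$, defined in \eqref{eq:E}, measures the cost of rerouting the cluster $X_i$. In Lemma~\ref{lem:cluster} we prove that
\begin{equation}\label{eq:cluster}
E_i\le\kappa\sum_{x\in X_i}\Big(\|m_x\|^2+\eta_xR_x+\frac12\sum_{j\in C_x}y_j\|c_i-c_j\|^2\Big),\quad\text{where } m_x=\sum_{j\in C_x}y_j(c_j-x).
\end{equation}
Multiply \eqref{eq:cluster} by $y_i$ and sum over $i$. By \eqref{eq:variance}, applied to the vectors $c_j-x$ with $j\in C_x$, a point $x$ contributes
$$\kappa\Big(z_x\big(\|m_x\|^2+\eta_xR_x\big)+z_xR_x-\|m_x\|^2\Big)\le\kappa R_x .$$
Therefore
\begin{equation}\label{eq:negative}
\Delta_0+\sum_{j\in\calK}y_j\Delta_j\le-\eps R .
\end{equation}
On average, then, the moves preserve $N$ and lower the potential. Since the loop has stopped, none of them lowers $V$. Lemma~\ref{lem:small} deduces from this that $R\le\eps\Phi/100$.

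A crude rounding is now enough. Lemma~\ref{lem:round} gives a set $T$ with $|T|\le\lceil|y|\rceil$ and
$$\cost(S\cup T)\le100R+\sum_x\eta_xb_x\le(1+\eps)\Phi\le(2.7+5\eps)\LP,$$
where the last step uses \eqref{eq:start}. Since $|S\cup T|\le N+1$, Theorem~\ref{thm:additive} follows.

\subsection{Detailed Analysis of the Moves}

Move $j$ will close a fraction $p_{ij}$ of each copy $i$. A point $x\in X_i\setminus X_j$ then loses part of its assignment. It sends a fraction $\theta_{ix}$ of the lost part to $c_j$ and the rest to $S$. We begin by choosing these fractions.

When a copy $i$ is fixed, we omit it from the subscripts of these quantities and write
$$I_j=X_i\cap X_j,\qquad O_j=X_i\setminus X_j,\qquad n_j=|I_j|,\qquad q_j=1-p_j,\qquad h_x=\sum_{j\in C_x}y_jq_j .$$
Throughout this subsection, $j$ ranges over all of $\calK$, including $j=i$, unless a smaller range is shown.

\begin{lemma}\label{lem:rates}
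For every copy $i$, there are numbers $p_0$, $p_j$ $(j\in\calK)$, and $\theta_x$ $(x\in X_i)$ in $[0,1]$ such that
\begin{enumerate}
\item[(a)] $p_0+\sum_jy_jp_j=1$;
\item[(b)] $p_j\,\theta(O_j)=q_jn_j$ for every $j$, and $p_j=0$ if $n_j=0$;
\item[(c)] $\theta_x\eta_x=(1-\theta_x)h_x$ and $\theta_x\sum_{j\notin C_x}y_jp_j=h_x$ for every $x\in X_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any $\theta\in[0,1]^{X_i}$, let $p_j=n_j/(n_j+\theta(O_j))$ if $n_j>0$, and let $p_j=0$ otherwise. Then (b) holds. The quantities $M=\sum_jy_jp_j$ and $h_x$ are continuous in $\theta$, and each $h_x$ is nondecreasing in $\theta$. For $x\in X_i$,
\begin{equation}\label{eq:outside}
\sum_{j\notin C_x}y_jp_j=M-(z_x-h_x)=M-1+\eta_x+h_x .
\end{equation}
Summing (b) with weights $y_j$ gives $\sum_x\theta_x\sum_{j\notin C_x}y_jp_j=\sum_xh_x$. By \eqref{eq:outside}, this says that
\begin{equation}\label{eq:M}
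(1-M)\,\theta(X_i)=\sum_{x\in X_i}\big(\theta_x\eta_x-(1-\theta_x)h_x\big).
\end{equation}

Let $\Omega$ be the set of all $\theta$ such that $\theta_x\eta_x\ge(1-\theta_x)h_x$ for every $x$, and $M\le1$. By \eqref{eq:M}, the condition $M\le1$ follows from the others whenever $\theta\ne0$. In particular, $\Omega$ contains the all-ones vector. As $\Omega$ is compact, we may choose $\theta\in\Omega$ that minimizes $\theta(X_i)$.

Suppose that the inequality for some $x$ is strict. Then $\theta_x>0$. A slight decrease of $\theta_x$ preserves this inequality and keeps $\theta\ne0$. It also preserves the inequalities for the other points, since no $h_{x'}$ increases. This contradicts minimality.

Hence the first identity in (c) holds. Now \eqref{eq:M} shows that $(1-M)\theta_x=0$ for every $x$. Multiplying \eqref{eq:outside} by $\theta_x$ gives the second identity. Finally, set $p_0=1-M$.
\end{proof}

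Part (c) is the balance property mentioned in the introduction. It implies that, for every function $F$ on $X_i$,
\begin{equation}\label{eq:flow}
\sum_jy_jp_j\sum_{x\in O_j}\theta_xF(x)=\sum_{x\in X_i}h_xF(x)=\sum_jy_jq_j\sum_{x\in I_j}F(x).
\end{equation}

We now define the moves. Let
$$r_{ij}=\big(\tfrac14-p_{ij}\big)^+,$$
and note that $r_{ij}\le q_{ij}$. Move $j$ lowers the weight of each copy $i$ to $q_{ij}y_i$. It lowers the assignment of $x\in X_i$ to $i$ from $y_i$ to $r_{ij}y_i$ if $x\in X_j$, and to $q_{ij}y_i$ otherwise. The result is a partial solution, and $K_j=\sum_iy_ip_{ij}$. Once $c_j$ is open, each unassigned unit of $x$ costs $\min(b_x,d_{xj})$. The new potential is therefore at most $\Phi+\Delta_j$, where
\begin{align*}
\Delta_j={}&\sum_{x\in X_j}\Big(\eta_x(d_{xj}-b_x)+\sum_{i\in C_x}y_i(1-r_{ij})(d_{xj}-\alpha d_{xi})\Big)\\
&+\sum_{x\notin X_j}\sum_{i\in C_x}y_ip_{ij}\Big(\theta_{ix}d_{xj}+(1-\theta_{ix})b_x-\alpha d_{xi}\Big).
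\end{align*}
Move $0$ multiplies the weight of each copy $i$, and all assignments to it, by $1-p_{i0}$. Thus
$$K_0=\sum_iy_ip_{i0},\qquad\Delta_0=\sum_x\sum_{i\in C_x}y_ip_{i0}(b_x-\alpha d_{xi}).$$
For a fixed copy $i$, let $e_{xj}=d_{xj}-(1+\kappa)d_{xi}$ and
\begin{equation}\label{eq:E}
E_i=\sum_jy_j\Big(p_j\sum_{x\in O_j}\theta_xe_{xj}-r_j\sum_{x\in I_j}e_{xj}\Big).
\end{equation}

\begin{lemma}\label{lem:moves}
The moves satisfy \eqref{eq:balance} and \eqref{eq:drift}.
\end{lemma}

\begin{proof}
The equality in \eqref{eq:balance} follows from Lemma~\ref{lem:rates}(a). For the inequality, consider the terms that carry a minus sign. In the first line of $\Delta_j$, their $y_j$-weighted total is at most $\sum_xz_x(\eta_xb_x+\alpha R_x)\le\Phi$. In the second line and in $\Delta_0$, their weighted total is at most $\alpha R\le\Phi$, again by (a).

To prove \eqref{eq:drift}, we collect the terms of $\Delta_0+\sum_jy_j\Delta_j$ that belong to a point $x$. For $i\in C_x$, equation \eqref{eq:outside} gives
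$$p_{i0}+\sum_{j\notin C_x}y_jp_{ij}=\eta_x+h_{ix}.$$
Together with (c), this shows that the coefficient of $b_x$ is
$$-z_x\eta_x+\sum_{i\in C_x}y_i\Big(p_{i0}+(1-\theta_{ix})\sum_{j\notin C_x}y_jp_{ij}\Big)=-z_x\eta_x+\sum_{i\in C_x}y_i\eta_x=0 .$$
The remaining terms of $x$ are
$$\eta_xR_x+\sum_{i\in C_x}y_i\Big(\sum_{j\in C_x}y_j(1-r_{ij})(d_{xj}-\alpha d_{xi})+\theta_{ix}\sum_{j\notin C_x}y_jp_{ij}d_{xj}-\alpha(\eta_x+h_{ix})d_{xi}\Big).$$
Since $r_{ij}\le q_{ij}$, the coefficient of $-\alpha y_id_{xi}$ is at least $z_x+\eta_x=1$. So we obtain an upper bound if we replace $\alpha$ by $1+\kappa$ and subtract $\eps R_x$. After this replacement, the terms that involve $r_{ij}$, $\theta_{ix}$, or $h_{ix}$ are, by (c), exactly the terms of $x$ in $\sum_iy_iE_i$. The other terms add up to
$$\eta_xR_x+z_xR_x-(1+\kappa)z_xR_x-(1+\kappa)\eta_xR_x=-\kappa R_x .$$
Summing over $x$ gives \eqref{eq:drift}.
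\end{proof}

The moves have used no geometry so far. For the next two lemmas, let
$$\delta=1-\frac\kappa2=\frac3{20},\qquad\gamma=\frac75,\qquad\tau=\frac7{16}.$$
Fix a copy $i$, and translate the space so that $c_i=0$. Let $\Theta=\theta(X_i)$, and let $g=\frac1\Theta\sum_{x\in X_i}\theta_xx$ be the weighted centroid of the cluster; if $\Theta=0$, let $g=0$. For $x\in I_j$, put
$$\omega_{xj}=q_j+p_j\theta_x=\theta_x+(1-\theta_x)q_j .$$
Parts (b) and (c) of Lemma~\ref{lem:rates} give, respectively,
\begin{equation}\label{eq:marginals}
\sum_{x\in I_j}\omega_{xj}=p_j\Theta,\qquad\qquad\sum_{j\in C_x}y_j\omega_{xj}=\theta_xz_x+(1-\theta_x)h_x=\theta_x .
\end{equation}

\begin{lemma}\label{lem:cluster}
Inequality \eqref{eq:cluster} holds.
\end{lemma}

\begin{proof}
We have $e_{xj}=\|c_j\|^2-2\ip{x}{c_j}-\kappa\|x\|^2$. We first turn the sums over $O_j$ in \eqref{eq:E} into sums over $I_j$. For the term $\|c_j\|^2$ we use (b), and for the term $\|x\|^2$ we use \eqref{eq:flow}. For the inner product we use
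$$p_j\sum_{x\in O_j}\theta_xx=p_j\Theta g-p_j\sum_{x\in I_j}\theta_xx=\sum_{x\in I_j}(\omega_{xj}g-p_j\theta_xx).$$
The result is the identity
\begin{equation}\label{eq:Einside}
E_i=\sum_jy_j\sum_{x\in I_j}\Big((q_j-r_j)\big(\|c_j\|^2-\kappa\|x\|^2\big)+2(p_j\theta_x+r_j)\ip{x}{c_j}-2\omega_{xj}\ip{g}{c_j}\Big).
\end{equation}

Next we bound the last term. Let $v_x=\sum_{j\in C_x}y_jq_j(c_j-x)$. By \eqref{eq:marginals},
$$\sum_{j\in C_x}y_j\omega_{xj}c_j=\theta_xx+\theta_xm_x+(1-\theta_x)v_x .$$
The Cauchy--Schwarz inequality gives $\|v_x\|^2\le h_xR_x$. Hence $(1-\theta_x)^2\|v_x\|^2\le\theta_x(1-\theta_x)\eta_xR_x$, by (c). It follows that
\begin{align*}
-2\theta_x\ip{g}{m_x}&\le\kappa\|m_x\|^2+\theta_x^2\|g\|^2/\kappa,\\
-2(1-\theta_x)\ip{g}{v_x}&\le\kappa\eta_xR_x+\theta_x(1-\theta_x)\|g\|^2/\kappa .
\end{align*}
We sum these over $x\in X_i$ and use $\sum_x\theta_xx=\Theta g$ and $2-1/\kappa=24/17\ge\gamma$. This gives
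$$-2\sum_jy_j\sum_{x\in I_j}\omega_{xj}\ip{g}{c_j}\le\kappa\sum_{x\in X_i}\big(\|m_x\|^2+\eta_xR_x\big)-\gamma\Theta\|g\|^2 .$$
By \eqref{eq:marginals}, $\Theta=\sum_jy_j\sum_{x\in I_j}\omega_{xj}$. Substituting in \eqref{eq:Einside}, we find that the left side of \eqref{eq:cluster} minus its right side is at most $\sum_jy_jG_j$, where
\begin{equation}\label{eq:G}
G_j=\sum_{x\in I_j}\Big(-(p_j+r_j-\delta)\|c_j\|^2+2(p_j\theta_x+r_j)\ip{x}{c_j}-\kappa(q_j-r_j)\|x\|^2-\gamma\omega_{xj}\|g\|^2\Big).
\end{equation}
Lemma~\ref{lem:pair} below, together with \eqref{eq:flow} for $F(x)=\|x-g\|^2$, shows that $\sum_jy_jG_j\le0$.
\end{proof}

\begin{lemma}\label{lem:pair}
For every $j\in\calK$, the quantity $G_j$ defined in \eqref{eq:G} satisfies
\begin{equation}\label{eq:pair}
G_j+\tau q_j\sum_{x\in I_j}\|x-g\|^2\le\tau p_j\sum_{x\in O_j}\theta_x\|x-g\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
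If $n_j=0$, both sides vanish. Assume that $n_j>0$, and write $p,q,r,c$ for $p_j,q_j,r_j,c_j$. Since $\tau\,(\frac{20}{13}+\frac1\gamma)=\frac{205}{208}<1$, the Cauchy--Schwarz inequality gives, for every vector $x$,
\begin{equation}\label{eq:basic}
\tau\|x-g\|^2\le\tfrac{13}{20}\|x\|^2+\gamma\|g\|^2 .
\end{equation}

\emph{Case 1: $p\le1/4$.} Here $p+r-\delta=\frac1{10}$, $q-r=\frac34$, and $0\le p\theta_x+r\le\frac14$. So the first two terms in \eqref{eq:G} add up to at most $\frac58\|x\|^2$. We also have $\frac34\kappa-\frac58=\frac{13}{20}$ and $\omega_{xj}\ge q$. The contribution of $x$ to the left side of \eqref{eq:pair} is therefore at most
$$-\tfrac{13}{20}\|x\|^2+q\big(\tau\|x-g\|^2-\gamma\|g\|^2\big),$$
which is nonpositive by \eqref{eq:basic}.

\emph{Case 2: $p>1/4$.} Here $r=0$. The function $H(x)=\kappa\|x\|^2+\gamma\|g\|^2-\tau\|x-g\|^2$ is nonnegative by \eqref{eq:basic}, and it is convex because $\kappa>\tau$. Let $t=\theta(I_j)\le n_j$. The left side of \eqref{eq:pair} equals
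$$-(p-\delta)n_j\|c\|^2+2p\sum_{x\in I_j}\theta_x\ip{x}{c}-q\sum_{x\in I_j}H(x)-\gamma pt\|g\|^2 .$$
If $t=0$, this is nonpositive. Otherwise, let $s=\frac1t\sum_{x\in I_j}\theta_xx$. Then $\sum_{x\in I_j}H(x)\ge\sum_{x\in I_j}\theta_xH(x)\ge tH(s)$. Maximizing over $c$, we bound the left side of \eqref{eq:pair} by
\begin{equation}\label{eq:left}
\frac{t^2}{n_j}\cdot\frac{p^2\|s\|^2}{p-\delta}-tW,\qquad\text{where } W=qH(s)+\gamma p\|g\|^2\ge0 .
\end{equation}
If $q=0$, then $\theta(O_j)=0$ by (b), so $s=g$. In this case \eqref{eq:left} is at most $t\|g\|^2(\frac{20}{17}-\frac75)\le0$.

Now let $q>0$. We have $\sum_{x\in O_j}\theta_x(x-g)=-t(s-g)$ and $\theta(O_j)=qn_j/p$. By the Cauchy--Schwarz inequality, the right side of \eqref{eq:pair} is at least
$$\frac{t^2}{n_j}\cdot\frac{\tau p^2\|s-g\|^2}{q}.$$
Since $t^2/n_j\le t$ and $W\ge0$, it is enough to prove that
$$\frac{p^2\|s\|^2}{p-\delta}-\frac{\tau p^2\|s-g\|^2}{q}\le W .$$
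Using $p^2-q^2=2p-1$, we rewrite this inequality as
\begin{equation}\label{eq:twovectors}
\Big(\frac{p^2}{p-\delta}-\kappa q\Big)\|s\|^2\le\gamma\|g\|^2+\xi\|s-g\|^2,\qquad\text{where }\xi=\frac{\tau(2p-1)}{q}.
\end{equation}
The number $\xi$ may be negative, but $\gamma+\xi=\frac{7(11-6p)}{80q}$ is positive. So the right side of \eqref{eq:twovectors} is convex in $g$, and its minimum is $\frac{\gamma\xi}{\gamma+\xi}\|s\|^2$. It remains to compare the coefficients of $\|s\|^2$, that is, to show that
$$\frac{540p^2-391p+51}{10(20p-3)}\le\frac{7(2p-1)}{11-6p}\qquad\text{for }\tfrac14\le p\le1 .$$
Both denominators are positive. After multiplying by their product, the right side minus the left side becomes
$$3240p^3-5486p^2+2787p-351=\Big(p-\frac34\Big)^2(3240p-626)+\frac{51}2\,p+\frac98,$$
which is positive for $p\ge1/4$.
\end{proof}

\section{Greedy Augmentation}\label{sec:greedy}

We now prove Theorem~\ref{thm:main} for $\beta>1$. We spend the remaining centers greedily, as in \cite{HT}. Let $\calC$ and $S^*$ be as in Theorem~\ref{thm:reduction}, and let $k_0=k_0(\eps)\ge1$ be an integer bound on the number of extra centers in Theorem~\ref{thm:additive}. If $k<(k_0+1)/\min(\eps,\beta-1)$, then $k$ is bounded by a constant. In that case we try all sets of at most $k$ candidates and obtain a $(1+\eps)$-approximation.

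Otherwise, Theorem~\ref{thm:additive} gives a set of at most $k+k_0$ centers with cost at most $(2.7+O(\eps))\OPT_k$. We perform $\ell=\lfloor\beta k\rfloor-k-k_0$ steps, each of which adds the candidate that lowers the cost the most. By the assumption on $k$, we have $\ell\ge0$ and $\ell\ge(\beta-1-\eps)k$.

For any current set $S$, assigning each point to its center in $S^*$ shows that
$$\sum_{c\in S^*}\big(\cost(S)-\cost(S\cup\{c\})\big)\ge\cost(S)-\cost(S^*).$$
Hence the next set $S'$ satisfies $\cost(S')-\cost(S^*)\le(1-1/k)\big(\cost(S)-\cost(S^*)\big)$. The initial difference is at most $(1.7+O(\eps))\OPT_k$, because $\cost(S^*)\ge\OPT_k$. So the final set has at most $\beta k$ centers, and its cost is at most
$$(1+\eps)\OPT_k+e^{1-\beta+\eps}\big(1.7+O(\eps)\big)\OPT_k=\big(1+1.7\,e^{1-\beta}+O(\eps)\big)\OPT_k .$$
Rescaling $\eps$ completes the proof for $\beta>1$.

\appendix

\section{Detailed Analysis of the Stopping Rule and the Rounding}\label{app:alg}

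We prove the two remaining lemmas used in Section~\ref{sec:alg}.

\begin{lemma}\label{lem:small}
At the end of the loop, $R\le\eps\Phi/100$.
\end{lemma}

\begin{proof}
Let $f>0$ be the right derivative of $\varphi$ at $N$. Consecutive slopes of $\varphi$ differ by the factor $1+\lambda$, and $(1+\lambda)^{L+1}\le e^{1/(2L)}\le1+1/L$. Hence
\begin{equation}\label{eq:phi}
\varphi(N-t)-\varphi(N)\le-ft+f|t|/L\qquad\text{for }|t|\le L .
\end{equation}

For $j\in\calK$ and $\sigma\in[0,1]$, consider the convex combination of $(y,z)$ and move $j$ that gives weight $\sigma$ to the move. The potential is affine in $z$ and does not increase when a center is added to $S$. Also, $V(S)\le V(S\cup\{c_j\})$, since the loop has stopped. Therefore
$$\Phi+\varphi(N)\le\Phi+\sigma\Delta_j+\varphi(N+1-\sigma K_j).$$
Let $t_j=K_j-1$. If $K_j\le L$, we take $\sigma=1$, and \eqref{eq:phi} gives $\Delta_j\ge ft_j-f|t_j|/L$. If $K_j>L$, we take $\sigma=L/K_j$, and \eqref{eq:phi} gives $\Delta_j\ge(1-1/L)^2fK_j\ge(1-2/L)ft_j$.

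For move $0$, let $t_0=K_0$. The optimality of $(y,z)$ gives $\varphi(N)\le\sigma\Delta_0+\varphi(N-\sigma K_0)$. Taking $\sigma>0$ small, we get $\Delta_0\ge(1-1/L)ft_0$. Thus every move satisfies
\begin{equation}\label{eq:each}
\Delta_j\ge ft_j-2f|t_j|/L .
\end{equation}
Since $L\ge4$, this implies in particular that $ft_j^+\le2\Delta_j^+$.

Set $y_0=1$, and let the following sums range over $\calK\cup\{0\}$. By \eqref{eq:balance}, $\sum_jy_jt_j=0$. By \eqref{eq:negative}, $\sum_jy_j\Delta_j^+\le\sum_jy_j\Delta_j^-$. Using \eqref{eq:balance} once more, we obtain
$$f\sum_jy_j|t_j|=2f\sum_jy_jt_j^+\le4\sum_jy_j\Delta_j^+\le4\sum_jy_j\Delta_j^-\le8\Phi .$$
Summing \eqref{eq:each} with weights $y_j$ and comparing with \eqref{eq:negative} now yields $\eps R\le16\Phi/L=\eps^2\Phi/100$.
\end{proof}

The next lemma loses a large constant on $R$ but nothing on the unassigned mass. Its proof follows the iterative rounding of \cite{KLS}.

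\begin{lemma}\label{lem:round}
Given a nonempty set $S\subseteq\calC$ and a partial solution $(y,z)$, one can find in polynomial time a set $T\subseteq\calC$ with $|T|\le\lceil|y|\rceil$ and $\cost(S\cup T)\le100R+\sum_x\eta_xb_x$.
\end{lemma}

\begin{proof}
We may assume that some distance between $X$ and $\calC$ is positive. Let $\rho_0=0$, let $\rho_1$ be the smallest positive such distance, and let $\rho_{s+1}=2\rho_s$ for $s\ge1$. Let $\ell$ be the first index for which $\rho_\ell$ is at least the largest such distance; it is polynomial in the input length. For $x\in X$ and $0\le s<\ell$, define a \emph{ball} $B$ of radius $\rho_s$ and its weight by
$$B=B_{x,s}=\{c\in\calC:\|x-c\|\le\rho_s\},\qquad w_B=\min(b_x,25\rho_{s+1}^2)-\min(b_x,25\rho_s^2).$$
Balls with different indices are treated as distinct. We say that $T$ \emph{serves} $B_{x,s}$ if $T$ has a center within distance $5\rho_s$ of $x$.

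For each $x$, the unserved balls correspond to an initial range of values of $s$, and their weights telescope. So $\cost(S\cup T)$ is at most the total weight of the unserved balls. Next, $(1-y(B_{x,s}))^+\le\eta_x+\sum_{c\notin B_{x,s}}z_{xc}$. The balls around $x$ have total weight $b_x$. Those that miss a given center $c$ have total weight at most $100\|x-c\|^2$, because $\rho_s<\|x-c\|$ implies $\rho_{s+1}\le2\|x-c\|$. Hence
$$Q:=\sum_Bw_B\big(1-y(B)\big)^+\le100R+\sum_x\eta_xb_x .$$
It suffices to find $T$ for which the unserved balls have total weight at most $Q$.

We maintain a set of \emph{pending} balls, a family $\calP$ of pairwise disjoint balls, and a vector $u\in\bbR^{\calC}$ such that
\begin{equation}\label{eq:laminar}
u\ge0,\qquad u(\calC)\le\lceil|y|\rceil,\qquad u(B)\ge1\ \text{ for all }B\in\calP .
\end{equation}
Initially all balls are pending, $\calP$ is empty, and $u=y$. We alternate two steps.
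\begin{enumerate}
\item While some pending ball $B$ has $u(B)\ge1$, remove it from the pending set. If every ball of $\calP$ that meets $B$ has a strictly larger radius than $B$, delete those balls from $\calP$ and insert $B$.
\item Replace $u$ by a vertex that maximizes $\sum_{B\text{ pending}}w_Bu(B)$ subject to \eqref{eq:laminar} and to $u(B)\le1$ for all pending $B$. Stop if $u(B)<1$ for all pending $B$.
\end{enumerate}
Every execution of Step 2, except the last, is followed by the removal of a pending ball. So the procedure takes polynomial time. Neither step increases $\sum_{B\text{ pending}}w_B(1-u(B))^+$, which initially equals $Q$.

At the end, no constraint of a pending ball is tight, so $u$ is a vertex of the polytope \eqref{eq:laminar}. The sets in \eqref{eq:laminar} form a laminar family and the right-hand sides are integers, so $u$ is integral. Let $T$ be its support. Every pending ball has $u(B)=0$, and so the pending balls have total weight at most $Q$.

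It remains to show that $T$ serves all other balls. We claim that if a ball of radius $\rho$ around $x$ was ever in $\calP$, then $T$ has a center within distance $3\rho$ of $x$. We use induction on the radius. If the ball is still in $\calP$, it contains a center of $T$. Otherwise, it was displaced by a ball that meets it and has radius $\rho'\le\rho/2$. The distance from $x$ to $T$ is then at most $\rho+\rho'+3\rho'\le3\rho$, which proves the claim. Finally, a ball that was removed from the pending set but not inserted met a ball of $\calP$ of radius $\rho'\le\rho$. For such a ball the distance is at most $\rho+\rho'+3\rho'\le5\rho$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} for $\beta=1$}\label{app:exact}

We remove the extra centers by the stability argument used in \cite{CGLSS,Spectral}. Since we have only a constant number of them, the following result of Awasthi, Blum, and Sheffet suffices.

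\begin{theorem}[\cite{ABS}]\label{thm:stable}
For all fixed $\sigma,\eps>0$, there is a randomized polynomial-time algorithm for Euclidean $k$-means with the following guarantee. If $\OPT_{k-1}>(1+\sigma)\OPT_k$, then with high probability it returns at most $k$ centers with cost at most $(1+\eps)\OPT_k$.
\end{theorem}

(Theorem~1.5 of \cite{Spectral}, which gives the factor $2+\eps$ under a weaker hypothesis, would serve equally well.)

Let $k_0$ be as in Section~\ref{sec:greedy}, and let $\sigma=\eps/k_0$. The case $\OPT_k=0$ is trivial. If $k\le k_0$, we use exhaustive search over the candidates of Theorem~\ref{thm:reduction}. Otherwise, we run the algorithm of Theorem~\ref{thm:additive} on these candidates with parameter $k-k_0$. We also run the algorithm of Theorem~\ref{thm:stable}, up to its time bound, with each of the parameters $k-k_0+1,\dots,k$. We return the cheapest of the resulting solutions that have at most $k$ centers.

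Let $k'$ be the smallest integer in $[k-k_0,k]$ such that $\OPT_{k'}\le(1+\sigma)^{k-k'}\OPT_k$. It exists because $k$ itself qualifies, and it satisfies $\OPT_{k'}\le e^{\eps}\OPT_k$. If $k'=k-k_0$, the first run opens at most $k$ centers and has cost at most $(2.7+5\eps)(1+\eps)\OPT_{k'}$. If $k'>k-k_0$, then by minimality
$$\OPT_{k'-1}>(1+\sigma)^{k-k'+1}\OPT_k\ge(1+\sigma)\OPT_{k'} .$$
So the run with parameter $k'$ has cost at most $(1+\eps)\OPT_{k'}$ with high probability. In both cases the cost is at most $(2.7+O(\eps))\OPT_k$, and rescaling $\eps$ completes the proof. \qed

\end{document}
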